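\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\Id}{Id}
\newcommand{\E}{\mathbb E}
\newcommand{\cE}{\mathcal E}
\newcommand{\1}{\mathbf 1}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{A Logarithmic Sobolev Inequality for the\\ Binary Fixed-Margin Swap Chain}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the lazy swap chain on $m\times n$ binary matrices mixes in
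\[
O\bigl(m^2n^2\log^7(mn)\bigr)
\]
steps, for all feasible row and column sums and from every starting matrix. The previous general bound, which follows from the sharp spectral gap of Fu, Qin, and Wang, was $O(m^3n^3)$. Some margins require order $m^2n^2\log\min(m,n)$ steps, so the worst-case mixing time is now known up to a polylogarithmic factor. The bound comes from a logarithmic Sobolev inequality whose constant is within a factor $O(\log^6(mn))$ of the worst-case spectral gap.

The proof first shows that the rows are spectrally independent with constant $2$. This makes a row-erasure process log-convex, and bounds entropy by a weighted two-row heat-bath energy plus a penalty for improbable rows. Both terms are then controlled by the swap energy, using the slack in the Gale--Ryser inequalities.
\end{abstract}

\tableofcontents

\section{Introduction}

Many conditional tests for binary data require a uniformly random $0/1$-matrix with the same row and column sums as an observed one \cite{BC}. The usual sampler is the swap chain, which looks at a random $2\times2$ submatrix and flips it whenever it is a checkerboard. We ask how long this chain must run when nothing is assumed about the margins or the starting point.

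Kannan, Tetali, and Vempala \cite{KTV} conjectured that polynomially many steps always suffice. For a long time this was known only under regularity or stability hypotheses; see \cite{MES,EGMMSS}. Fu, Qin, and Wang \cite{FQW} proved the conjecture by showing that the spectral gap is always at least $\binom m2^{-1}\binom n2^{-1}$. That gap is attained. However, passing from a gap to a mixing time costs the logarithm of the number of states, which can be of order $mn$. The resulting bound is $O(m^3n^3)$, and to our knowledge it has remained the best one for arbitrary margins.

Sharper results are available for sparse degree sequences. Tikhomirov and Youssef \cite{TY1,TY2} proved optimal logarithmic Sobolev and mixing estimates for regular bipartite graphs of fixed degree. Robertson \cite{Rob} obtained mixing time $O(\Delta^2N\log N)$ for the switch chain on simple graphs with maximum degree $\Delta$ and $N\ge C\Delta^8$ edges. For arbitrary degree sequences of simple graphs, the bound $2n^8$ has been announced \cite{OAI}.

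In this paper we replace the factor $mn$ by a power of $\log(mn)$, for all margins. In the square case the mixing bound drops from $O(n^6)$ to $O(n^4\log^7n)$, and the exponent $4$ is optimal. We do this by upgrading the Poincar\'e inequality of \cite{FQW} to a logarithmic Sobolev inequality, at a polylogarithmic cost in the constant. We do not determine the correct power of the logarithm; see Remark~\ref{rem:sharp}.

The proof starts from the three-row inequality of \cite{FQW}. In Section~\ref{sec:entropy} we deduce from it that the rows are spectrally independent \cite{ALO} with constant $2$, and we turn this into an entropy inequality. That spectral gaps imply spectral independence is a general principle \cite{AJKPV}, but we need the exact constant. The log-convexity argument is a weighted, continuous version of the local-to-global argument of Alev and Lau \cite{AL}. The closest earlier result of this type is due to Miao and Yin \cite{MY}, who derive a logarithmic Sobolev inequality from spectral stability, with only a logarithmic loss when marginal probabilities are at least inverse polynomial. Entropy factorization under constant marginal bounds was proved in \cite{CLV}.

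Such marginal bounds fail here for two reasons. First, a typical row may have entropy of order $n$. We compensate by giving such rows large weights, and we show in Section~\ref{sec:comparison} that the swap energy can pay for these weights. Second, an atypical row may be far less likely than its entropy suggests. Section~\ref{sec:atypical} introduces two statistics that measure how atypical a matrix is, and bounds them by the energy, in the spirit of Lyapunov criteria for functional inequalities \cite{CGWW}. Section~\ref{sec:rows} shows that the weights and these two statistics control the probability of every set of rows.

\section{Main Result}

Let $m,n\ge2$, and let $\Omega=\Omega(r,c)$ be the set of $m\times n$ binary matrices with row sums $r$ and column sums $c$. We assume $\Omega\ne\varnothing$. Let $\pi$ be the uniform measure on $\Omega$. Expectations, norms and inner products refer to $\pi$, and
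\[
\Ent(g)=\E[g\log g]-\E[g]\log\E[g].
\]
The letter $C$ denotes an absolute constant that may change from line to line. Put
\[
\ell=\lceil\log_2(mn)\rceil,\qquad K=\binom m2\binom n2 .
\]

Write $X\sim Y$ if $Y$ is obtained from $X$ by a \emph{swap}, that is, by exchanging the patterns
$\left(\begin{smallmatrix}1&0\\0&1\end{smallmatrix}\right)$ and
$\left(\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\right)$
in one $2\times2$ submatrix. Swaps connect $\Omega$ \cite{Ryser}. The lazy swap chain moves from $X$ to each $Y\sim X$ with probability $1/(2K)$, and otherwise stays at $X$. Its Dirichlet form is $\cE/(2K)$, where
\[
\cE(f)=\frac12\,\E\sum_{Y\sim X}\bigl(f(X)-f(Y)\bigr)^2
\]
is the \emph{energy} of $f$. In this notation, the main theorem of \cite{FQW} reads
\begin{equation}\label{eq:poincare}
\Var(f)\le\tfrac12\,\cE(f).
\end{equation}

\begin{theorem}[Main theorem]\label{thm:main}
For all feasible margins and all $f:\Omega\to\mathbb R$,
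\[
\Ent(f^2)\le C\log^6(mn)\,\cE(f).
\]
Consequently, for $0<\varepsilon\le1/2$, the total-variation mixing time of the lazy swap chain satisfies
\[
t_{\rm mix}(\varepsilon)\le C\binom m2\binom n2\left(\log^7(mn)+\log\varepsilon^{-1}\right).
\]
\end{theorem}

\begin{remark}[Sharpness up to logarithms]\label{rem:sharp}
Let $k=\lfloor\min(m,n)/2\rfloor$. Form a $k\times k$ array of $2\times2$ blocks in which block $(i,j)$ is all ones if $i+j\le k$, the identity if $i+j=k+1$, and zero otherwise. Pad it with zeros to size $m\times n$, and take its margins.

For $0\le i\le k$, consider the rectangle $[2i]\times[2(k-i)]$ and the rectangle formed by the complementary rows and columns. The margins determine the number of ones in the first minus the number in the second, and here this difference is as large as possible. Hence all entries are forced, except that each antidiagonal block may be either permutation matrix. So $\Omega$ is a $k$-dimensional cube, and a step refreshes any given coordinate with probability $1/K$. The coupon-collector bound \cite[Section~7.3]{LP} gives
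\[
t_{\rm mix}(1/4)\ge C^{-1}m^2n^2\log\min(m,n).
\]
We expect that $\Ent(f^2)\le C\cE(f)$ for all margins, which would give mixing time $O(m^2n^2\log(mn))$. Our argument does not prove this.
\end{remark}

For $U\subseteq\Omega$, let $\partial U$ be the set of swap edges leaving $U$. When the matrices have $N\ge2$ ones, the \emph{lazy switch chain} holds with probability $1/2$, and otherwise picks two of the ones uniformly and performs the swap they determine, if there is one.

\begin{corollary}[Small-set expansion and the switch chain]\label{cor:main}
For all feasible margins, every nonempty $U\subseteq\Omega$ satisfies
\[
|\partial U|\ge\frac{|U|}{C\log^6(mn)}\,\log\frac{|\Omega|}{|U|}.
\]
Moreover, the lazy switch chain has $t_{\rm mix}(\varepsilon)\le CN^2(\log^7N+\log\varepsilon^{-1})$ for $0<\varepsilon\le 1/2$.
\end{corollary}

\section{From Two-row Updates to Entropy}\label{sec:entropy}

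\subsection{Two-row updates}

We identify row $a$ of $X$ with its support $X_a\subseteq[n]$, and set
\[
N_{ab}=|X_a\setminus X_b|,\qquad T_{ab}=N_{ab}+N_{ba}.
\]
Write $X\sim_{ab}Y$ for a swap in rows $a,b$, and let $\cE_{ab}$ be the corresponding part of the energy, so that $\cE=\sum_{a<b}\cE_{ab}$.

An \emph{$(a,b)$-fiber} is a maximal set of matrices in $\Omega$ that agree outside rows $a,b$. Let $E_{ab}$ and $\Var_{ab}$ denote mean and variance on the fiber, and put $R_{ab}=\Id-E_{ab}$. On a fiber, the number $N_{ab}$ and the set $X_a\triangle X_b$ of \emph{free} columns are constant. The swaps in rows $a,b$ form the Johnson graph on the $N_{ab}$-subsets of the free columns. Unless this graph is a single vertex, its Laplacian has spectral gap $T_{ab}\ge2$ \cite{DSh}. Therefore
\begin{equation}\label{eq:fiber}
T_{ab}\Var_{ab}f\le\frac12\,E_{ab}\sum_{Y\sim_{ab}X}\bigl(f(X)-f(Y)\bigr)^2 .
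\end{equation}
In particular, $\norm{R_{ab}f}^2=\E\Var_{ab}f\le\frac12\cE_{ab}(f)$.

Besides \eqref{eq:poincare}, we use the following result from \cite{FQW}. It is Theorem~5.1 there, combined with the proof of Lemma~4.1, which follows Caputo \cite{Caputo}.

\begin{proposition}[Fu--Qin--Wang]\label{prop:FQW}
Let $\theta,\theta'$ denote unordered pairs of rows, and let $g:\Omega\to\mathbb R$. If $\theta\cap\theta'=\varnothing$, then $\ip{R_\theta g}{R_{\theta'}g}\ge0$. For every triple $T$ of rows,
\[
\sum_{\theta,\theta'\subseteq T,\ \theta\ne\theta'}\ip{R_\theta g}{R_{\theta'}g}\ge0 .
\]
\end{proposition}

\subsection{Spectral independence of the rows}

For $A\subseteq[m]$, let $X_A=(X_a)_{a\in A}$, and let $P_A$ be conditional expectation given $X_A$. We write $\pi(X_A)$ for the probability that a uniform matrix agrees with $X$ in the rows of $A$. We abbreviate $A\cup\{a\}$ and $A\setminus\{a\}$ to $A+a$ and $A-a$.

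\begin{lemma}[Spectral independence]\label{lem:SI}
Suppose that $P_{A+a}\varphi_a=\varphi_a$ and $P_A\varphi_a=0$ for each $a\notin A$. Then
\[
\Bigl\lVert\sum_{a\notin A}\varphi_a\Bigr\rVert^2\le2\sum_{a\notin A}\norm{\varphi_a}^2 .
\]
\end{lemma}

\begin{proof}
Given $X_A$, the other rows form a uniform fixed-margin matrix. So we may assume $A=\varnothing$. We may also assume $m\ge3$, since the claim is trivial for at most two terms.

Let $\varphi=\sum_a\varphi_a$. By connectivity, the kernel of $\sum_\theta R_\theta$ consists of the constants, so $\varphi=\sum_\theta R_\theta g$ for some $g$. Let $S_i$ be the sum of $\ip{R_\theta g}{R_{\theta'}g}$ over ordered pairs with $|\theta\cap\theta'|=i$. Then $\norm\varphi^2=S_2+S_1+S_0$, and $S_1,S_0\ge0$ by Proposition~\ref{prop:FQW}.

Put $z_a=\sum_{\theta\not\ni a}R_\theta g$. Then $P_{\{a\}}z_a=0$ and $\sum_az_a=(m-2)\varphi$, while
\[
\sum_a\norm{z_a}^2=(m-2)S_2+(m-3)S_1+(m-4)S_0\le(m-2)\norm\varphi^2 .
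\]
Apply Cauchy--Schwarz to $(m-2)\norm\varphi^2=\sum_a\ip{\varphi-P_{\{a\}}\varphi}{z_a}$. This gives $\sum_a\norm{\varphi-P_{\{a\}}\varphi}^2\ge(m-2)\norm\varphi^2$, that is, $\sum_a\norm{P_{\{a\}}\varphi}^2\le2\norm\varphi^2$. Applying Cauchy--Schwarz to $\norm\varphi^2=\sum_a\ip{P_{\{a\}}\varphi}{\varphi_a}$ finishes the proof.
\end{proof}

\subsection{An entropy inequality}

\begin{proposition}[Entropy bound with a penalty]\label{prop:entropy}
Given $s_1,\dots,s_m>0$, define
\[
\mathcal V(X)=\sum_{A\subseteq[m]}\frac1{\pi(X_A)}\prod_{a\in A}e^{-s_a^2/2}.
\]
If $\E f^2=1$, then
\[
\Ent(f^2)\le\sum_{a<b}s_as_b\norm{R_{ab}f}^2+\E[f^2\log\mathcal V].
\]
\end{proposition}

\begin{proof}
\emph{Step 1: erasing rows.}
For $\tau\ge0$, define $p_a=p_a(\tau)\in(0,1]$ and $q_a=1-p_a$ by
\[
-\log p_a-q_a=\tau s_a^2/2 .
\]
For $\tau>0$, put $\eta_a=s_a^2/(2q_a)$. Differentiation gives
\begin{equation}\label{eq:p}
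p_a'=-\eta_ap_a,\qquad p_a''=\eta_a^2p_a+\eta_a^2p_a^2/q_a .
\end{equation}
Let $A$ be a random set containing each $a$ independently with probability $p_a$, and let $\mathbf E$ denote expectation over $A$. Set $M(\tau)=\mathbf EP_A$.

A single row is determined by the others, so $P_A=\Id$ if $|A|\ge m-1$. Also $q_a\sim s_a\sqrt\tau$ as $\tau\downarrow0$. Hence
\begin{equation}\label{eq:small}
M(\tau)=\Id-\tau Q+o(\tau),\qquad Q=\sum_{a<b}s_as_bR_{ab}.
\end{equation}

\emph{Step 2: a second-order inequality.}
Fix $\tau>0$. For $a\notin B$, put $\Delta_a^B=P_{B+a}-P_B$. To a function $g$ associate two families of functions indexed by $A$,
\[
(Jg)_A=P_Ag,\qquad (Hg)_A=\sum_{a\in A}\eta_a\Delta_a^{A-a}g,
\]
and give such families the inner product $\mathbf E\ip{\cdot}{\cdot}$. We claim that
\begin{equation}\label{eq:JH}
\ip{\tilde g}{Mg}=\ip{J\tilde g}{Jg},\qquad
\ip{\tilde g}{M'g}=-\ip{J\tilde g}{Hg},\qquad
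\ip g{M''g}\ge\norm{Hg}^2 .
\end{equation}
The two identities follow from the definitions and \eqref{eq:p}.

For the inequality, regard $\Phi=\mathbf E\norm{P_Ag}^2$ as a multiaffine function of $(p_a)$, so that $\partial_a\Phi=\mathbf E\norm{\Delta_a^{A-a}g}^2$. For distinct $a,b\notin B$,
\begin{align*}
\ip{\Delta_a^{B+b}g}{\Delta_b^{B+a}g}
={}&\norm{P_{B+a+b}g}^2-\norm{P_{B+a}g}^2-\norm{P_{B+b}g}^2+\norm{P_Bg}^2\\
&+\ip{\Delta_a^Bg}{\Delta_b^Bg}.
\end{align*}
It follows that
\[
\norm{Hg}^2=\sum_a\eta_a^2p_a\,\partial_a\Phi+\sum_{a\ne b}\eta_a\eta_bp_ap_b
\Bigl(\partial_a\partial_b\Phi+\mathbf E\ip{\Delta_a^{A-a-b}g}{\Delta_b^{A-a-b}g}\Bigr).
\]
On the other hand, $\ip g{M''g}=\sum_ap_a''\,\partial_a\Phi+\sum_{a\ne b}p_a'p_b'\,\partial_a\partial_b\Phi$. Subtract, use \eqref{eq:p}, and put $\varphi_a=(\eta_ap_a/q_a)\Delta_a^Ag$ for $a\notin A$. The result is
\[
\ip g{M''g}-\norm{Hg}^2
=\mathbf E\Bigl[\sum_{a\notin A}\norm{\varphi_a}^2-\sum_{a,b\notin A,\ a\ne b}\ip{\varphi_a}{\varphi_b}\Bigr].
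\]
This is nonnegative by Lemma~\ref{lem:SI}, which proves \eqref{eq:JH}.

\emph{Step 3: log-convexity.}
Let $W:\Omega\to\mathbb R$ act by multiplication. Let $\lambda(\tau)$ be the largest eigenvalue of the positive semidefinite operator
\[
F(\tau)=e^{\tau W/2}M(\tau)e^{\tau W/2}.
\]
We show that $\log\lambda$ is convex. Fix $\tau_0>0$ and a top unit eigenvector $\xi$ of $F(\tau_0)$. Put $g=e^{\tau W/2}\xi$ and $\psi(\tau)=\ip g{Mg}$. Then $\psi\le\lambda$, with equality at $\tau_0$. At $\tau_0$ we have
\[
\ip{g''}{Mg}=\tfrac14\lambda\norm{W\xi}^2\ge\tfrac14\ip{W\xi}{FW\xi}=\ip{g'}{Mg'}.
\]
Together with \eqref{eq:JH}, this gives, at $\tau_0$,
\[
\psi=\norm{Jg}^2,\qquad\psi'=\ip{Jg}{2Jg'-Hg},\qquad\psi''\ge\norm{2Jg'-Hg}^2 .
\]
By Cauchy--Schwarz, $(\log\psi)''(\tau_0)\ge0$. Thus the continuous function $\log\lambda$ is touched from below at each $\tau_0>0$ by a smooth function whose second derivative there is nonnegative. Such a function is convex.

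\emph{Step 4: conclusion.}
We have $\log\lambda(0)=0$. By \eqref{eq:small}, the right derivative of $\log\lambda$ at $0$ is the largest eigenvalue of $W-Q$. Convexity therefore gives
\[
\E[f^2W]-\ip f{Qf}\le\log\lambda(1)\le\log\operatorname{tr}F(1)\le\log\E[e^W\mathcal V].
\]
The last step uses $p_a(1)\le e^{-s_a^2/2}$ and the fact that $P_A$ has diagonal entries $\pi(X)/\pi(X_A)$. If $f$ has no zeros, take $W=\log(f^2/\mathcal V)$. The general case follows by continuity.
\end{proof}

\section{A Weighted Comparison with the Heat-bath Updates}\label{sec:comparison}

\subsection{Slack and row weights}

From now on, order the columns so that $c_1\ge\dots\ge c_n$. For $S\subseteq[n]$, define
\[
e_a(S)=\min(r_a,|S|)-|X_a\cap S|\ge0,\qquad
G(S)=\sum_ae_a(S)=\sum_a\min(r_a,|S|)-\sum_{u\in S}c_u .
\]
Although $e_a(S)$ depends on $X$, the sum $G(S)$ does not. It is the slack in a Gale--Ryser inequality.

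We call $j\in\{0,\dots,n\}$ a \emph{cut}, and write $e_a(j)=e_a([j])$ and $G_j=G([j])$. Since the columns are sorted, $G(S)\ge G_{|S|}$. If $j\ge r_a$, then $e_a(j)$ counts the ones of row $a$ in the columns $(j,n]$. If $j\le r_a$, it counts the zeros of row $a$ in $[j]$. Its maximum over $j$ is the number of \emph{defects} of the row,
\[
d_a=e_a(r_a)=|X_a\setminus[r_a]| .
\]
The weight of row $a$ is
\[
h_a=\min\{h\in\mathbb Z_{\ge1}:h\,|B_a(h)|\ge G_{r_a}\},\qquad
B_a(h)=\{b\in[m]:|r_b-r_a|\le h\}.
\]
Informally, $h_a$ is the share of row $a$ when the slack at $r_a$ is divided among the rows with similar sums.

\begin{proposition}[Weighted comparison]\label{prop:comparison}
For every $f$,
\[
\sum_{a\ne b}h_a\norm{R_{ab}f}^2\le C\ell\,\cE(f).
\]
\end{proposition}

Inequality \eqref{eq:fiber} suffices on fibers where $T_{ab}$ is at least of order $h_a$. When rows $a$ and $b$ are closer than this, we use a path comparison \cite{DSC93} that routes their swaps through other rows.

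\subsection{Routing through a third row}

\begin{lemma}[Routing]\label{lem:routing}
Let $a,b,z$ be distinct rows, and let $n_z$ be the number of columns in which these three rows are not all equal. Then
\[
\E\sum_{Y\sim_{ab}X}\frac{N_{za}N_{bz}}{T_{ab}\,n_z}\bigl(f(X)-f(Y)\bigr)^2
\le C\bigl(\cE_{az}(f)+\cE_{bz}(f)\bigr),
\]
where all counts are evaluated at $X$.
\end{lemma}

\begin{proof}
Write $(u:a\to b)$ for moving a one in column $u$ from row $a$ to row $b$. Suppose that $Y$ arises from $X$ by $(u:a\to b)$ and $(v:b\to a)$. Choose $w\in X_z\setminus X_a$ and $x\in X_b\setminus X_z$, in one of $N_{za}N_{bz}$ ways. The columns $u,w,x$ are distinct. Let $Z\in\Omega$ arise from $X$ by
\[
(u:a\to b),\qquad(w:z\to a),\qquad(x:b\to z).
\]
Two swaps lead from $X$ to $Z$: one in rows $a,z$ and columns $u,w$, and one in rows $b,z$ and columns $u,x$. They are made in this order if $X_{zu}=0$, and in the opposite order if $X_{zu}=1$.

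If $v\notin\{w,x\}$, the same construction with $v$ in place of $u$ leads from $Y$ to $Z$. If $v=w$, then $Y$ and $Z$ differ by one swap in rows $b,z$ and columns $v,x$. If $v=x$, they differ by one swap in rows $a,z$ and columns $v,w$. In every case we obtain a path of at most four swaps between $X$ and $Y$, each in rows $a,z$ or in rows $b,z$. Give this path the weight $1/(T_{ab}(X)n_z)$. By Cauchy--Schwarz, it suffices to show that the paths through any one edge have total weight at most $C$.

Along a path, $n_z$ is constant. Only $w$ and $x$ can become newly free for the pair $(a,b)$, so $T_{ab}\le T_{ab}(X)+2\le2T_{ab}(X)$ along the path. Orient its edges towards $Z$. Fix an oriented edge with initial matrix $X^*$. Fix also which of the above cases occurs, the position of the edge in the path, and the labels of its two columns. There are boundedly many such choices, and the remaining column labels then determine the path.

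If $v\notin\{w,x\}$, two labels remain. One of them is $u$ or $v$, and it lies in $X_a^*\triangle X_b^*$. The other is $w$ or $x$, and it is one of the $n_z$ nonconstant columns. So there are at most $T_{ab}(X^*)n_z$ paths, each of weight at most $2/(T_{ab}(X^*)n_z)$. If $v\in\{w,x\}$, only one column remains to be chosen. Then there are at most $n_z$ paths, each of weight at most $1/n_z$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:comparison}]
Rows with $h_a=1$ contribute at most $\cE(f)$ in total. Let $h_a\ge2$, and put $h=h_a-1$ and $B_a=B_a(h)$, so that $h|B_a|<G_{r_a}$. By \eqref{eq:fiber}, the $(a,b)$-fibers with $T_{ab}>h/8$ contribute at most $16\,\cE_{ab}(f)$ to $h_a\norm{R_{ab}f}^2$.

Suppose now that $0<T_{ab}\le h/8$, which forces $b\in B_a$. We have
\[
\sum_z\min(N_{az},N_{za})=G(X_a)\ge G_{r_a}>h|B_a| .
\]
A row $z$ with $T_{az}<4T_{ab}$ lies in $B_a$ and contributes at most $h/4$ to this sum. This includes $z=a$ and $z=b$. For any other $z$, we have $n_z\le T_{az}+T_{ab}\le\frac54T_{az}$. If $N_{az}\ge N_{za}$, then $N_{bz}\ge N_{az}-T_{ab}\ge T_{az}/4$. Otherwise $N_{zb}\ge T_{az}/4$ in the same way. Hence
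\[
\sum_{z\ne a,b}\frac{N_{za}N_{bz}+N_{zb}N_{az}}{n_z}
\ge\frac15\sum_{z:\,T_{az}\ge4T_{ab}}\min(N_{az},N_{za})\ge\frac3{20}\,h|B_a| .
\]
Combine this with \eqref{eq:fiber} and with Lemma~\ref{lem:routing} for both $(a,b,z)$ and $(b,a,z)$. We get
\[
h_a\,\E\bigl[\1_{\{T_{ab}\le h/8\}}\Var_{ab}f\bigr]
\le\frac{C\,\1_{\{b\in B_a\}}}{|B_a|}\sum_{z\ne a,b}\bigl(\cE_{az}(f)+\cE_{bz}(f)\bigr).
\]
Sum over $a$ and $b$. The terms $\cE_{az}$ give at most $C\cE(f)$. For the terms $\cE_{bz}$, it is enough to show that
\[
\sum_{a:\,b\in B_a}|B_a|^{-1}\le2(1+\log m)\qquad\text{for each }b.
\]
List the rows $a$ in this sum with $r_a\ge r_b$ in increasing order of $r_a$. For the $k$th of them, $B_a$ contains the first $k$, so $|B_a|\ge k$. The rows with $r_a<r_b$ are treated symmetrically.
\end{proof}

\section{Energy Bounds for Atypical Matrices}\label{sec:atypical}

Throughout this section, $\E f^2=1$. We show that if $f$ has small energy, then the measure $f^2\pi$ sees few overloaded rows and few ones or zeros far from their natural position.

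\subsection{Overloaded rows}

\begin{lemma}[Overload bound]\label{lem:overload}
Let $a$ be a row, $B$ a nonempty set of rows, $V$ a set of columns, and $D\ge\ell$. Assume that $r_b\ge r_a-D$ for all $b\in B$, and that every matrix in $\Omega$ has at most $D|B|/2$ ones in $B\times V$. Put $y_b=|X_b\cap V|$ for each row $b$. Then
\[
\E\bigl[f^2y_a\1_{\{y_a\ge100D\}}\bigr]\le8\sum_{b\in B-a}\cE_{ab}(f)+8(mn)^{-6}.
\]
The same statement holds with rows and columns interchanged.
\end{lemma}

\begin{proof}
For $b\in B$, let $\mathcal B_b$ be the event that $y_a\ge100D$ and $y_b\le D$. It is empty if $b=a$. Consider an $(a,b)$-fiber that meets $\mathcal B_b$, and let $k$ be its number of free columns in $V$. Then $T_{ab}\ge k\ge99D$, and so $N_{ba}\ge(T_{ab}-D)/2\ge T_{ab}/3$.

On this fiber, the number of free columns in $V$ held by row $b$ is hypergeometric with mean at least $k/3$. On $\mathcal B_b$ it is at most $D\le k/6$. By Hoeffding's inequality for sampling without replacement \cite{Hoeffding}, the conditional probability of $\mathcal B_b$ is at most $e^{-k/18}\le(mn)^{-7}$.

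On $\mathcal B_b$ we also have $y_a\le k+D\le2T_{ab}$. Use $f^2\le2(f-E_{ab}f)^2+2E_{ab}f^2$ and \eqref{eq:fiber}, and average over fibers. This gives
\[
\E[f^2y_a\1_{\mathcal B_b}]\le4\,\cE_{ab}(f)+4(mn)^{-6}.
\]
In every matrix, at least half of the rows $b\in B$ have $y_b\le D$. Averaging over $b\in B$ proves the claim. The column version follows by transposition.
\end{proof}

Put
\[
D_a=4h_a+\ell,\qquad\Theta(X)=\sum_ad_a\1_{\{d_a\ge100D_a\}}.
\]
Take $B=B_a(h_a)$ and $V=(r_a,n]$. The number of ones in $B\times V$ is at most $\sum_{b\in B}(e_b(r_a)+h_a)\le2h_a|B|$, so Lemma~\ref{lem:overload} applies with $D=D_a$. Summing over $a$, and separately taking $f=1$, we obtain
\begin{equation}\label{eq:theta}
\E[f^2\Theta]\le16\,\cE(f)+1,\qquad\E d_a\le100D_a+1 .
\end{equation}

\subsection{Windows}

We need a notion of distance between cuts that is adapted to the margins. For cuts $j<j'$, define the \emph{area}
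\[
\alpha(j,j')=(j'-j)\,\bigl|\{b:j<r_b<j'\}\bigr| .
\]
Call $[j,j']$ \emph{admissible} if $2\alpha(j,j')\le G_y$ for every cut $y\in[j,j']$. Intervals of length one have area zero and are admissible. Fix cuts
\[
0=j_0<j_1<\dots<j_I=n
\]
such that each \emph{window} $[j_{i-1},j_i]$ is admissible, with $I$ as small as possible. Set $j_k=0$ for $k<0$ and $j_k=n$ for $k>I$. By minimality, the union of two consecutive windows is never admissible.

Let $L=4000\,\ell^4$. For $k\in\mathbb Z$, define
\[
\Lambda_k(X)=\sum_{a:\ r_a\le j_{k-L}}e_a(j_k)+\sum_{a:\ r_a\ge j_{k+L}}e_a(j_k),
\qquad\Lambda=\sum_k\Lambda_k .
\]
Thus $\Lambda_k$ is the part of the slack at $j_k$ that is carried by rows at least $L$ windows away. It vanishes unless $0<k<I$.

\subsection{Slack carried by distant rows}

\begin{proposition}[Distant rows]\label{prop:distant}
We have $\E[f^2\Lambda]\le CL\,\cE(f)+C$.
\end{proposition}

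\begin{proof}
Exchanging zeros with ones and reversing the column order sends $r_a$ to $n-r_a$ and the cut $j$ to $n-j$. It preserves the energy, the quantities $e_a(j)$, and admissibility. So it suffices to treat the first sum in $\Lambda_k$. That sum vanishes unless $L<k<I$. Fix such a $k$, and put
\[
A=\{a:r_a\le j_{k-L}\},\qquad Z(y)=\text{the number of ones of $X$ in }A\times(y,n].
\]
The sum in question equals $Z(j_k)$. Let $\cE^{(k)}$ be the part of $\cE(f)$ coming from swaps that involve a column in $(j_{k-L},j_k]$ or a row whose sum lies in that interval. Since $\sum_k\cE^{(k)}\le4L\,\cE(f)$, it suffices to prove
\begin{equation}\label{eq:onecut}
\E[f^2Z(j_k)]\le C\cE^{(k)}+C/(mn).
\end{equation}

\emph{Step 1: choosing cuts with small slack.}
Group the $L$ windows between $j_{k-L}$ and $j_k$ into $L/2$ consecutive pairs. The union $[j,j']$ of a pair is not admissible. So it has positive area and contains a cut $y$ with $G_y<2\alpha(j,j')$. Round the two factors of $\alpha(j,j')$ down to powers of two, $\sigma_0$ and $\rho_0$. There are at most $\ell^2$ possible outcomes, so some outcome $(\sigma_0,\rho_0)$ occurs for at least $2000\,\ell^2$ pairs.

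Put $q=200\,\ell$, $\sigma=q\sigma_0$ and $\rho=q\rho_0$. Taking a cut from every $(q+1)$st of these pairs, we find cuts $y_0<y_1<\dots<y_{4\ell}$ in $[j_{k-L},j_k]$ such that
\[
G_{y_i}\le g:=\frac{8\sigma\rho}{q^2},\qquad
y_i-y_{i-1}\ge\sigma,\qquad
\bigl|\{b:y_{i-1}<r_b<y_i\}\bigr|\ge\rho .
\]
Note that $g\le\sigma\rho/400$ and $\sigma,\rho\ge200\,\ell$. We will prove that
\begin{equation}\label{eq:recursion}
\E[f^2Z(y_{i+4})]\le\tfrac14\,\E[f^2Z(y_i)]+C\cE^{(k)}+C(mn)^{-5}.
\end{equation}
Since $Z(j_k)\le Z(y_{4\ell})$ and $Z(y_0)\le mn$, iterating this $\ell$ times gives \eqref{eq:onecut}.

To simplify notation, let $i=0$. Choose sets $B'$ and $B$ of $\rho$ rows each, with sums in $(y_0,y_1)$ and $(y_2,y_3)$ respectively. Choose sets $U\subseteq(y_1,y_2]$ and $U'\subseteq(y_3,y_4]$ of $\sigma$ columns each.

\emph{Step 2: heavy rows and columns.}
Call a row $a\in A$ \emph{heavy} if it has at least $\sigma/2$ ones in $(y_1,n]$. There are at most $G_{y_1}\le g$ ones in $B'\times(y_1,n]$, and $r_b\ge r_a$ for $b\in B'$. So Lemma~\ref{lem:overload} applies to row $a$, with the rows $B'$ and $D=\sigma/200$.

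Let $A^*=\{b:r_b\le y_3\}$, which contains $A\cup B$. Call a column $v>y_4$ \emph{heavy} if it has at least $\rho/2$ ones in the rows of $A^*$. There are at most $G_{y_3}\le g$ ones in $A^*\times U'$, and $c_u\ge c_v$ for $u\in U'$. So the column version of Lemma~\ref{lem:overload} applies to column $v$, with the columns $U'$ and $D=\rho/200$.

Write $Z(y_4)=Z_{\rm h}+Z_{\rm l}$, where $Z_{\rm h}$ counts the ones that lie in a heavy row or a heavy column. Summing the above bounds over $a$ and $v$ gives
\[
\E[f^2Z_{\rm h}]\le C\cE^{(k)}+C(mn)^{-5}.
\]

\emph{Step 3: moving the other ones to the left.}
Let $(a,v)$ be a one counted by $Z_{\rm l}$. Row $a$ has at least $\sigma/2$ zeros in $U$, and column $v$ has at least $\rho/2$ zeros in $B$. The rectangle $B\times U$ has at most $G_{y_2}\le g$ zeros. Hence at least $\sigma\rho/4-g\ge\sigma\rho/8$ pairs $(b,u)\in B\times U$ satisfy
\[
X_{au}=X_{bv}=0,\qquad X_{bu}=1 .
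\]
Each such pair gives a swap from $X$ to a matrix $Y$ with $Y_{au}=Y_{bv}=1$.

Conversely, a given $Y$ arises in this way at most $g\,Z(y_1)$ times, with $Z(y_1)$ evaluated at $Y$. Indeed, there are at most $Z(y_1)$ choices for $(a,u)$ and at most $G_{y_3}$ choices for $(b,v)$. Summing the inequality $f(X)^2\le2f(Y)^2+2(f(X)-f(Y))^2$ over all these swaps yields
\[
\frac{\sigma\rho}8\,\E[f^2Z_{\rm l}]\le2g\,\E[f^2Z(y_1)]+C\cE^{(k)} .
\]
Since $16g/(\sigma\rho)\le1/4$ and $Z(y_1)\le Z(y_0)$, this proves \eqref{eq:recursion}.
\end{proof}

\section{The Probability of Prescribed Rows}\label{sec:rows}

It remains to bound the penalty in Proposition~\ref{prop:entropy}.

\begin{proposition}[Prescribed rows]\label{prop:rows}
For every $X\in\Omega$ and $A\subseteq[m]$,
\[
\log\frac1{\pi(X_A)}\le1+C\ell\Bigl(\Lambda(X)+L\sum_{a\in A}\bigl(d_a(X)+\E d_a\bigr)\Bigr).
\]
\end{proposition}

We use two standard monotonicity facts.
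\begin{enumerate}
\item[(M1)] If $c_u\ge c_v$, then $\E X_{bu}\ge\E X_{bv}$ for every row $b$.
\item[(M2)] If $t'$ majorizes $t$, then $|\Omega(r',t')|\le|\Omega(r',t)|$ for any row sums $r'$.
\end{enumerate}
To see these, fix all columns except $u$ and $v$, and let $T$ be the number of rows with exactly one $1$ in these two columns. A completion is a choice of the $(T+c_u-c_v)/2$ such rows that have their $1$ in column $u$. This proves (M1). It also shows that the number of completions does not decrease when one unit is transferred from a column sum to another that is smaller by at least two. Such transfers and permutations generate the majorization order, which proves (M2).

Fix $X$ and $A$. Let $t$ be the vector of column sums of the rows of $X$ outside $A$, and write $t(S)=\sum_{u\in S}t_u$. The slack lost at the cut $y$ by deleting the rows in $A$ is
\[
\delta_y=G_y-\min_{|S|=y}\sum_{b\notin A}e_b(S)
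=G_y-\sum_{b\notin A}\min(r_b,y)+\max_{|S|=y}t(S).
\]
It satisfies $0\le\delta_y\le G_y$. Let $\delta_i^*$ be the maximum of $\delta_y$ over the window $[j_{i-1},j_i]$. Proposition~\ref{prop:rows} follows at once from the next two lemmas.

\subsection{The loss of slack}

\begin{lemma}[Locality of the loss]\label{lem:loss}
We have
\[
\sum_{i=1}^I\delta_i^*\le6\Lambda(X)+(6L+1)\sum_{a\in A}\bigl(d_a(X)+2\,\E d_a\bigr).
\]
\end{lemma}

\begin{proof}
Let $y\in[j_{i-1},j_i]$, and let $S$ maximize $t(S)$ among sets of size $y$. Put $j^-=j_{i-1-2L}$ and $j^+=j_{i+2L}$. We first replace $S$ by a set that lies between $[j^-]$ and $[j^+]$.

Exchange $V=S\setminus[j^+]$ for a set $U\subseteq[y]\setminus S$ of the same size. A row with $r_b\ge j_{i+L}$ has at most $e_b(j_i)$ zeros in $U$. Any other row has at most $e_b(j^+)$ ones in $V$. So $t(V)-t(U)\le\Lambda_i+\Lambda_{i+2L}$.

Next, insert the missing elements of $[j^-]$, and delete equally many elements larger than $y$. A row with $r_b\le j_{i-1-L}$ has at most $e_b(j_{i-1})$ ones in the deleted columns. Any other row has at most $e_b(j^-)$ zeros in the inserted columns. So this step lowers $t$ by at most $\Lambda_{i-1}+\Lambda_{i-1-2L}$.

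The resulting set $S'$ has size $y$ and satisfies $[j^-]\subseteq S'\subseteq[j^+]$. Moreover,
\begin{equation}\label{eq:loss}
\delta_y\le\Lambda_{i-1-2L}+\Lambda_{i-1}+\Lambda_i+\Lambda_{i+2L}
+G_y-G(S')+\sum_{a\in A}e_a(S').
\end{equation}

Let $A_i=\{a\in A:j_{i-1-3L}<r_a<j_{i+3L}\}$. If $r_a\le j_{i-1-3L}$, then $e_a(S')\le e_a(j^-)$. If $r_a\ge j_{i+3L}$, then $e_a(S')\le e_a(j^+)$. So the rows in $A\setminus A_i$ contribute at most $\Lambda_{i-1-2L}+\Lambda_{i+2L}$ to \eqref{eq:loss}.

For the remaining terms, let $\bar e_b(\cdot)$ be the mean of $e_b(\cdot)$ under $\pi$. By (M1), $\bar e_b(S')\ge\bar e_b(y)$ for every row $b$. Since $G=\sum_b\bar e_b$, it follows that
\[
G_y-G(S')+\sum_{a\in A_i}e_a(S')
\le\sum_{a\in A_i}\bigl(\bar e_a(y)+e_a(S')-\bar e_a(S')\bigr).
\]
Here $\bar e_a(y)\le\E d_a$. Also $|X_a'\setminus X_a|\le d_a(X')+d_a(X)$ for all $X'\in\Omega$, so $e_a(S')-\bar e_a(S')\le\E d_a+d_a(X)$.

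Finally, take the maximum over $y$ and sum over $i$. Each $\Lambda_k$ occurs at most six times, and each row lies in at most $6L+1$ of the sets $A_i$.
\end{proof}

\subsection{An encoding argument}

We compare two counts by a short modification of the matrix, as in the stability arguments of Jerrum and Sinclair \cite{JS}. Because of (M2), the modified matrix need not have the target margins exactly.

\begin{lemma}[Encoding]\label{lem:encoding}
Let $k=3\sum_i\delta_i^*+2\sum_{a\in A}\E d_a$. Then $\pi(X_A)\ge\frac12(mn)^{-2k}$.
\end{lemma}

\begin{proof}
By Markov's inequality, at least half of the matrices $X'\in\Omega$ satisfy $\sum_{a\in A}d_a(X')\le2\sum_{a\in A}\E d_a$. Fix such an $X'$. In each row $b$, match the zeros in $[r_b]$ with the ones in $(r_b,n]$, in any fixed manner. A matched zero $u$ and one $v$ form an \emph{arc} $(b,u,v)$, which \emph{covers} the cuts $y$ with $u\le y<v$.

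The number of arcs of row $b$ covering $y$ is $e_b(y)$, evaluated at $X'$. Hence exactly $G_y$ arcs cover $y$. To \emph{undo} an arc is to move its one from $v$ to $u$. Any set of arcs can be undone simultaneously.

We undo some arcs in the rows outside $A$, and consider only arcs in those rows. For each window $[j,j']=[j_{i-1},j_i]$, write $\delta=\delta_i^*$ and $\alpha=\alpha(j,j')$. Call an arc \emph{inner} if all the cuts it covers lie strictly between $j$ and $j'$. An inner arc has $j<u\le r_b<j'$ and is determined by $(b,u)$, so there are at most $\alpha$ inner arcs. Select
\begin{itemize}
\item the $\delta$ arcs covering $j$ that extend furthest to the right, or all of them if there are fewer;
\item the $\delta$ arcs covering $j'$ that extend furthest to the left, or all of them if there are fewer;
\item all inner arcs, provided that $\alpha\le\delta$.
\end{itemize}
Undo every arc that is selected for some window. There are at most $3\sum_i\delta_i^*$ of these. Then delete the rows in $A$, and call the resulting matrix $Y$.

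We claim that each cut $y$ is covered by at most $G_y-\delta_y$ arcs of $Y$. Let $y$ lie in the window $[j,j']$. The claim is clear if at least $\delta$ arcs covering $y$ were undone. Otherwise, every arc covering both $y$ and an endpoint of the window was undone, so only inner arcs can still cover $y$. If $\alpha\le\delta$, none remain. If $\alpha>\delta$, admissibility shows that at most $\alpha\le G_y-\alpha\le G_y-\delta$ remain. This proves the claim.

Let $t'$ be the column sums of $Y$. By the definition of $\delta_y$, the claim says that $t'([y])\ge\max_{|S|=y}t(S)$ for every $y$. The vectors $t'$ and $t$ have the same total, so $t'$ majorizes $t$.

Now record the undone arcs together with all arcs of $X'$ in the rows of $A$. This is a set of at most $k$ arcs, so there are at most $(mn^2+1)^k\le(mn)^{2k}$ possible records. The record determines $t'$, and the record and $Y$ together determine $X'$. By (M2), for each record the number of possible $Y$ is at most
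\[
\bigl|\Omega\bigl((r_b)_{b\notin A},t\bigr)\bigr|=|\Omega|\,\pi(X_A).
\]
Hence $|\Omega|/2\le(mn)^{2k}\,|\Omega|\,\pi(X_A)$.
\end{proof}

\section{Proofs of the Main Theorem and Corollary~\ref{cor:main}}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We have $\sum_{a\in A}d_a\le\Theta+100\sum_{a\in A}D_a$. By Proposition~\ref{prop:rows} and \eqref{eq:theta}, there is therefore an absolute constant $C_1$ such that, for all $X$ and $A$,
\[
\log\frac1{\pi(X_A)}\le1+C_1\ell\bigl(\Lambda(X)+L\,\Theta(X)\bigr)+C_1\ell L\sum_{a\in A}D_a .
\]
Apply Proposition~\ref{prop:entropy} with
\[
s_a^2=2\,(C_1\ell LD_a+\ell)\le C\ell^5(h_a+\ell).
\]
Since $\sum_Ae^{-\ell|A|}=(1+e^{-\ell})^m\le e$, we get $\log\mathcal V\le2+C_1\ell(\Lambda+L\Theta)$. Let $\E f^2=1$. By \eqref{eq:theta} and Proposition~\ref{prop:distant},
\[
\E[f^2\log\mathcal V]\le C\ell^5\bigl(\cE(f)+1\bigr).
\]
By \eqref{eq:fiber} and Proposition~\ref{prop:comparison},
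\[
\sum_{a<b}s_as_b\norm{R_{ab}f}^2\le\frac12\sum_{a\ne b}s_a^2\norm{R_{ab}f}^2\le C\ell^6\cE(f).
\]
By homogeneity, every $f$ therefore satisfies
\[
\Ent(f^2)\le C\ell^6\cE(f)+C\ell^5\,\E f^2 .
\]
Rothaus's lemma \cite[Lemma~5.1.4]{BGL} states that $\Ent(f^2)\le\Ent((f-\E f)^2)+2\Var(f)$. Apply the previous bound to $f-\E f$ and use \eqref{eq:poincare}. This gives $\Ent(f^2)\le C\ell^6\cE(f)$.

For the mixing time we use \cite[Theorem~3.7 and Corollary~3.8]{DSC96}. Suppose that a reversible chain has nonnegative spectrum and spectral gap $\gamma$, and that its Dirichlet form is at least $\beta\Ent(f^2)$ for all $f$. Then, for $0<\varepsilon\le1/2$,
\begin{equation}\label{eq:mixing}
t_{\rm mix}(\varepsilon)\le C\Bigl(\beta^{-1}\log\log\frac{e^2}{\pi_{\min}}+\gamma^{-1}\log\varepsilon^{-1}\Bigr).
\end{equation}
The lazy swap chain has $\beta^{-1}\le CK\ell^6$, $\gamma^{-1}\le K$ and $\pi_{\min}\ge2^{-mn}$. This proves the theorem.
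\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
For $f=\1_U$, we have $\Ent(f^2)=\pi(U)\log(1/\pi(U))$ and $\cE(f)=|\partial U|/|\Omega|$. The first claim follows from Theorem~\ref{thm:main}.

For the second claim, delete all empty rows and columns, so that $m,n\le N$. If only one row or one column remains, then $|\Omega|=1$ and there is nothing to prove. Otherwise the lazy switch chain has Dirichlet form $\cE/\bigl(2\binom N2\bigr)$. Now apply \eqref{eq:mixing}, using \eqref{eq:poincare} and Theorem~\ref{thm:main}.
\end{proof}

\end{document}
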